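\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem*{clm}{Claim}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\numberwithin{equation}{section}

\title{Upper and lower bounds on the $\Lambda(p)$ constants \\ of M\"obius Cantor sets}
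\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\Lambda(p)$ constant of a set of frequencies measures how far exponential sums over the set can be from square-root cancellation in $L^p$.
Bourgain showed that random sets are as good as their size permits, and random Cantor sets are known to satisfy optimal Fourier restriction estimates.
In this article, we show that nonlinearity can take the place of randomness.
For every Schottky limit set and every continued fraction Cantor set, we determine the $\Lambda(p)$ constant at scale $1/R$, for all real $p\ge 2$, up to a factor $R^\eps$.
It follows that a Patterson--Sullivan measure of dimension $\de$ satisfies the $L^2\to L^p$ extension estimate for all $p>2/\de$, which is optimal, and that Dyatlov's additive energy conjecture for Schottky limit sets is true.
The proof builds on the local comparison that Cladek, Davey and Taylor used for the Favard curve length.
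\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a subset of $\{1,\ldots,N\}$ and let $p>2$.
The {\bf $\Lambda(p)$ problem} asks how large $S$ can be if every trigonometric polynomial with frequencies in $S$ satisfies
\begin{equation}\label{Lp}
\Big(\int_0^1\Big|\sum_{n\in S}a_ne(ny)\Big|^pdy\Big)^{1/p}\lesssim\Big(\sum_{n\in S}|a_n|^2\Big)^{1/2}.
\end{equation}
Here $e(t)=e^{2\pi it}$, $A\lesssim B$ means that $A\le CB$ for a constant $C$, and $A\simeq B$ means that $A\lesssim B\lesssim A$.
Taking $a_n=1$ and looking near $y=0$ shows that $|S|\lesssim N^{2/p}$.
Rudin \cite{Ru60} attained this size by algebraic constructions when $p$ is an even integer.
Bourgain \cite{Bo89} attained it for every $p>2$ by choosing $S$ at random.

Suppose now that the frequencies are taken from a given Cantor set $X$ of dimension $\de$.
At scale $1/R$, such a set supplies about $R^\de$ frequencies, so the most that one can hope for is \eqref{Lp} with $p=2/\de$.
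The following quantity records how close $X$ comes.

\begin{defn}[$\Lambda(p)$ constant]\label{LpDef}
Let $X\subset\R$ be compact, $R\ge1$ and $p\ge2$.
Then $\Lambda_p(X,R)$ is the least constant such that
\[
\Big(\frac1R\int_0^R\Big|\sum_{x\in\Xi}a_xe(xy)\Big|^pdy\Big)^{1/p}\le\Lambda_p(X,R)\Big(\sum_{x\in\Xi}|a_x|^2\Big)^{1/2}
\]
for every $1/R$-separated subset $\Xi$ of the $1/R$-neighborhood of $X$ and all coefficients $a_x$.
\end{defn}

\begin{rem}\label{intRem}
Taking $R=N$ shows that the set of integers $S_N=\{n:\dist(n,NX)\le1\}$ satisfies \eqref{Lp} with constant $\Lambda_p(X,N)$.
\end{rem}

One reason to study $\Lambda_p(X,R)$ is its connection to the {\bf Fourier restriction problem} for a measure $\mu$ on $X$, which asks for which $p$ we have
\begin{equation}\label{ext}
\|\widehat{f\,d\mu}\|_{L^p(\R)}\lesssim\|f\|_{L^2(\mu)}.
\end{equation}
This fails when $p<2/\de$.
The general positive result is due to Mockenhaupt \cite{Mo00} and Mitsis \cite{Mi02}, with the endpoint added by Bak and Seeger \cite{BS11}.

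\begin{thm}[Mockenhaupt, Mitsis, Bak, Seeger]\label{MMBS}
If $\mu(I)\lesssim|I|^\de$ for all intervals $I$ and $|\widehat\mu(y)|\lesssim|y|^{-\beta/2}$, then \eqref{ext} holds for $p\ge2+4(1-\de)/\beta$.
\end{thm}

\noindent
Since $\beta\le\de$ for a measure on a set of dimension $\de$, this never goes below $4/\de-2$.
Hambrook and \L aba \cite{HL13} showed that these hypotheses alone do not give more.
Special measures can do better.
Chen and Seeger \cite{CS17} found examples when $1/\de$ is an integer, and \L aba and Wang \cite{LW18} proved the following.

\begin{thm}[\L aba, Wang]\label{LW}
For each $\de\in(0,1)$, there is a probability measure on a set of Hausdorff dimension $\de$ for which \eqref{ext} holds for all $p>2/\de$.
\end{thm}

\noindent
These measures are random, and we know of no earlier deterministic example.
For the Patterson--Sullivan measure of a Schottky group, Bourgain and Dyatlov \cite{BD17} proved Fourier decay with a small exponent, and Lequen and Sahlsten \cite{LS26} recently gave an explicit exponent when $\de>1/2$.
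Thus Theorem \ref{MMBS} applies, but only for large $p$.
Decoupling constants of linear Cantor sets were studied in \cite{CDGJLM}.

A second reason is the {\bf additive energy}
\[
\mathcal E_k(\mu,h)=\mu^{2k}\{|x_1+\cdots+x_k-x_{k+1}-\cdots-x_{2k}|\le h\}.
\]
For an Ahlfors regular measure of dimension $\de$, the easy bounds are $h^{\min(2\de,1)}\lesssim\mathcal E_2(\mu,h)\lesssim h^\de$.
Dyatlov and Zahl \cite{DZ16}, who related this quantity to spectral gaps on hyperbolic surfaces, improved the upper bound by a small power depending on the regularity constant.
Cladek and Tao \cite{CT21} enlarged that power.
Dyatlov \cite[\S5]{Dy19} conjectured that for Schottky limit sets, the lower bound is the truth up to a factor $h^{-\eps}$.
Dimension and absolute continuity are by now well understood for many convolutions of nonlinear Cantor measures \cite{HS12,ARW26}, but those results do not give this bound.

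We now introduce our sets.
Let $I_1,\ldots,I_{2r}\subset\R$, $r\ge2$, be disjoint compact intervals, and write $\bar a$ for $a+r$ modulo $2r$.
Let $g_1,\ldots,g_{2r}\in\SL_2(\R)$ satisfy $g_{\bar a}=g_a^{-1}$, and suppose that the M\"obius map $g_a$ sends the complement of the interior of $I_{\bar a}$ onto $I_a$.
These maps generate a discrete group $\Gamma$, called a Schottky group.
For a word $\mathbf a=a_1\cdots a_m$ with $a_{j+1}\ne\bar a_j$, put $I_{\mathbf a}=g_{a_1}\cdots g_{a_{m-1}}(I_{a_m})$.
The {\bf Schottky limit set} is the intersection over $m$ of the unions of these intervals.
For a finite set $B$ of at least two positive integers, the {\bf continued fraction Cantor set} $C(B)$ consists of the numbers $[0;a_1,a_2,\ldots]$ with all $a_j\in B$.
By a {\bf M\"obius Cantor set} we mean a set of either kind.
Each is Ahlfors regular of some dimension $\de\in(0,1)$, and in the Schottky case the Patterson--Sullivan measure is an Ahlfors regular measure on it.

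Our first main result determines the growth of the $\Lambda(p)$ constants.

\begin{thm}[Bounds for the $\Lambda(p)$ constant]\label{main}
Let $X$ be a M\"obius Cantor set of dimension $\de$, and let $\phi$ be a $C^2$ diffeomorphism of $\R$.
For every $p\ge2$ and $\eps>0$, there is $C>0$ such that for all $R\ge1$,
\[
C^{-1}R^{\max(0,\,\de/2-1/p)}\le\Lambda_p(\phi(X),R)\le CR^{\max(0,\,\de/2-1/p)+\eps}.
\]
In particular, $\Lambda_{2/\de}(\phi(X),R)\lesssim R^\eps$.
\end{thm}

The second gives the range of Theorem \ref{LW} without randomness.

\begin{thm}[Optimal restriction]\label{restr}
Let $\mu$ be the Patterson--Sullivan measure on a Schottky limit set of dimension $\de$.
Then \eqref{ext} holds for every $p>2/\de$, and it fails for every $p<2/\de$.
\end{thm}

The case $k=2$ of the third is Dyatlov's conjecture.

\begin{thm}[Additive energy]\label{energy}
Let $X$ and $\phi$ be as in Theorem \ref{main}.
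Let $\mu$ be a probability measure on $\phi(X)$ with $\mu(I)\lesssim|I|^\de$ for all intervals $I$.
For every $k\ge1$, $\eps>0$ and $h\in(0,1]$,
\[
h^{\min(k\de,1)}\lesssim\mathcal E_k(\mu,h)\lesssim h^{\min(k\de,1)-\eps}.
\]
\end{thm}

Unlike Bourgain's theorem, Theorem \ref{main} loses a factor $R^\eps$, and we do not know how far this can be reduced.
On the other hand, it covers every real $p$ and needs no genericity assumption.
Theorem \ref{restr} has no such loss.

The starting point is an idea of Cladek, Davey and Taylor \cite{CDT22}, later developed in \cite{LMT26}.
They cut the four-corner Cantor set into pieces at the square-root scale.
On each piece a curved projection acts as a linear one, and curvature makes the angle vary, so that a nonlinear problem becomes an average of linear problems.
Here we cut an exponential sum into local blocks.
Each block is a linear exponential sum over a dilated model set, and the nonlinearity of M\"obius maps makes the dilation vary.
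We then only have to treat most dilations, which we do with a second moment estimate.

Some other ingredients also have a history.
The cutting is the fast Fourier transform \cite{CT65}, whose use for Cantor sets goes back to Dyatlov and Jin \cite{DJ17}.
The benefit of generic dilations was suggested there and in \cite{Dy19}, and it was exploited for particular Cantor sets by Kangabire \cite{Ka24}.
The spreading of scaling ratios in nonlinear Cantor sets is central to \cite{MY01,HS12}, and our use of the sum-product theorem follows \cite{BD17}.
Approaching an extreme norm through a family of intermediate ones is in the spirit of \cite{Sh19}, and our near/far splitting is in the spirit of \cite{BG11}.

To see that nonlinearity is needed, consider the middle-half Cantor set $C$, which has dimension $1/2$.
Let $R=4^n$, and let $\Xi$ consist of the $2^n$ points $\sum_{j\le n}a_j4^{-j}$ with $a_j\in\{0,3\}$.
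Each digit contributes six solutions of $x_1+x_2=x_3+x_4$, so there are at least $6^n$ solutions in $\Xi$.
Hence $\Lambda_4(C,R)\ge(3/2)^{n/4}$, a positive power of $R$.

The rest of the article runs as follows.
Section \ref{Sets} reduces our sets to products of positive matrices and gives examples.
Section \ref{Dil} studies the dilations.
Section \ref{UB} proves Theorem \ref{main}, and Section \ref{Cons} deduces Theorems \ref{restr} and \ref{energy}.

\section{The Cantor sets}\label{Sets}

\subsection{Simplifications}

Fix $\de\in(0,1)$.
Below, $Q$ is a large parameter.
Implicit constants may depend on the constant $K$ in the next definition, on the number of matrices being multiplied, and on the exponents in play.
They never depend on $Q$ or on the particular matrices.
We write $A\lessapprox B$ if $A\lesssim(\log Q)^{O(1)}B$.
The entries of a $2\times2$ matrix are called $a,b$ (top row) and $c,d$ (bottom row), and the matrix acts by $z\mapsto(az+b)/(cz+d)$.

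\begin{defn}[Alphabets]\label{alph}
A finite family $\cA$ of elements of $\SL_2(\R)$, called letters, is a {\em $Q$-alphabet} with constant $K$ if the following hold.
\begin{enumerate}
\item[(A1)] All entries of all letters lie in $[K^{-1}Q^{1/2},KQ^{1/2}]$.
\item[(A2)] Each interval of length $1/Q$ contains $\ga(1)$ for at most $K$ letters $\ga$, and it contains $\ga^T(1)$ for at most $K$ letters $\ga$.
\item[(A3)] $|\cA|\le KQ^\de$.
\end{enumerate}
\end{defn}

The condition on transposes is where nonlinearity enters.

\begin{lem}[Products of letters]\label{prod}
Let $\cA_1,\ldots,\cA_j$ be $Q$-alphabets, and let $G=\ga_1\cdots\ga_j$ with $\ga_i\in\cA_i$.
\begin{enumerate}
\item[(i)] The entries of $G$ are $\simeq Q^{j/2}$, and $G([0,\infty])$ is an interval of length $\simeq Q^{-j}$ consisting of numbers $\simeq1$.
\item[(ii)] Entry by entry, $G=(1+O(Q^{-j}))\,v_Gu_G$, where $v_G=(1,c/a)^T$ and $u_G=(a,b)$.
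\item[(iii)] A given interval of length $Q^{-j}$ meets $G([0,\infty])$ for only $O(1)$ words $(\ga_1,\ldots,\ga_j)$.
\end{enumerate}
Parts (i) and (iii) also hold for $G^T$.
In particular, the words of length $j$ form a $Q^j$-alphabet.
\end{lem}

\begin{proof}
The entries of $G$ are sums of positive terms of size $Q^{j/2}$, and $G([0,\infty])=[b/d,a/c]$ has length $1/(cd)$.
This gives (i), and (ii) follows from $d=bc/a+1/a$.
For (iii), the interval meets $\ga_1([0,\infty])$, which by (i) and (A2) leaves $O(1)$ choices of $\ga_1$.
Since $\ga_1'(z)\simeq Q^{-1}$ for $z\simeq1$, each choice forces $\ga_2\cdots\ga_j([0,\infty])$ to meet an interval of length $O(Q^{1-j})$.
Now induct.
The definition of an alphabet is invariant under transposition.
\end{proof}

\begin{lem}[Covering by words]\label{cover}
Let $X$ be a M\"obius Cantor set of dimension $\de$.
There is $K$ such that for every $n$ and all large $Q$, the set $X$ is covered by $O(1)$ sets of the form
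\[
\bigcup_{\ga_1\in\cA_1,\ldots,\ga_n\in\cA_n}\psi\big(\ga_1\cdots\ga_n([0,\infty])\big).
\]
Here the $\cA_i$ are $Q$-alphabets with constant $K$, and $\psi$ belongs to a fixed finite set of M\"obius maps with no pole in $(0,\infty)$.
\end{lem}

\begin{proof}
Let $X$ be a Schottky limit set, and choose $\psi_a\in\SL_2(\R)$ mapping $[0,\infty]$ onto $I_a$.
Let $Z$ be the set of words $\mathbf a$ such that $|I_{\mathbf a}|\le1/Q$ and no proper prefix has this property.
By \cite[\S2]{BD17}, $|I_{\mathbf a}|\simeq1/Q$ for $\mathbf a\in Z$, and $|Z|\lesssim Q^\de$.
From the infinite word of a point of $X$, read off $n$ successive words of $Z$, each beginning with the last symbol of the one before.
Fix the $n+1$ symbols at the ends of these words, which can be done in $O(1)$ ways.
Replacing each word $\mathbf a=a_1\cdots a_m$ by
\[
\ga=\pm\psi_{a_1}^{-1}g_{a_1}\cdots g_{a_{m-1}}\psi_{a_m}
\]
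gives the covering, and (A3) holds.

The map $\ga$ sends $[0,\infty]$ onto $\psi_{a_1}^{-1}(I_{\mathbf a})$, and $I_{\mathbf a}\subset I_{a_1a_2}$ lies in the interior of $I_{a_1}$.
Hence $a/c\simeq b/d\simeq1$ and $|cd|\simeq Q$.
The inverse of $g_{a_1}\cdots g_{a_{m-1}}$ sends the endpoints of $I_{a_1}$ into $I_{\bar a_{m-1}}$, which is disjoint from $I_{a_m}$.
Therefore $-d/c=\ga^{-1}(\infty)$ lies in a fixed compact subset of $(-\infty,0)$.
With the right choice of sign, (A1) follows.

Suppose that $|\ga_1(1)-\ga_2(1)|\le1/Q$ for two letters of one alphabet.
Their four columns have length $\simeq Q^{1/2}$ and slopes within $O(1/Q)$ of one another.
The entries of $\ga_1^{-1}\ga_2$ are determinants of pairs of these columns, so they are $O(1)$.
Since $\ga_1^{-1}\ga_2$ lies in one of finitely many discrete groups, there are $O(1)$ choices of $\ga_2$.
The same argument with rows and $\ga_2\ga_1^{-1}$ completes (A2).

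For $C(B)$, take $\psi$ to be the identity.
The letters are the products of an even number $m$ of matrices $\left(\begin{smallmatrix}0&1\\1&a_i\end{smallmatrix}\right)$, $a_i\in B$, stopped as soon as the continuant $q_m$ exceeds $Q^{1/2}$.
Their entries $p_{m-1},p_m,q_{m-1},q_m$ are comparable, which gives (A1).
Discreteness of $\SL_2(\Z)$ gives (A2) as above, and then Ahlfors regularity gives (A3).
\end{proof}

\subsection{Examples}

The set $C(\{1,2\})$ has dimension $\de=0.5312\ldots$
By Remark \ref{intRem}, the integers within distance $1$ of $N\cdot C(\{1,2\})$ form a set of size $\simeq N^{2/p}$ that satisfies \eqref{Lp} with constant $O(N^\eps)$, where $p=2/\de=3.76\ldots$

Every $\de\in(0,1)$ is the dimension of a Schottky limit set, for instance that of a three-funnel surface with suitable boundary lengths.
So Theorem \ref{main} gives such sets of integers for every $p>2$.

Finally, $\phi$ may agree near $X$ with any M\"obius map whose pole is away from $X$.
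Thus our results also apply to the stereographic projections of pieces of the limit set that appear in \cite{DZ16}.

\section{The dilations}\label{Dil}

A product of letters contracts by a factor that is governed by its first column.
In this section, we show that very few words can keep this factor in prescribed thin sets at all places and scales.
We first treat independent random letters using the sum-product theorem.
A density increment then shows that any large set of words looks independent somewhere.

A {\bf window} is a set of indices $W=(i,i+m]$.
It is {\bf dyadic} if $m$ is a power of two that divides $i$.
A vector in $\R^2$ is {\bf balanced} if its entries are positive and comparable.
We write $e_1=(1,0)^T$.

\begin{prop}[Few words are always resonant]\label{few}
For all $\eps,\kappa\in(0,1)$, there is an integer $J=J(\eps,\kappa)$ such that the following holds with $n=2^J$, for every $K$ and all large $Q$.
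Let $\cA_1,\ldots,\cA_n$ be $Q$-alphabets, and let $u$ be a row vector with entries $\simeq1$.
For a word $w=(\ga_1,\ldots,\ga_n)$, put $\tau_i(w)=\log(u\ga_1\cdots\ga_ie_1)$.
For each dyadic window $W=(i,i+m]\subset(0,n]$, let $\Omega_W(w)\subset\R$ be covered by $Q^{(1-\kappa)m}$ intervals of length $Q^{-m}$, and suppose that it depends only on the letters with indices in $(i-m,i+m]$.
Then at most $Q^{\eps n}$ words satisfy $\tau_i(w)\in\Omega_W(w)$ for all such $W$.
\end{prop}

We use the following theorem of Bourgain \cite[Lemma 8.43]{Bo10}, in the form given in \cite[Proposition 3.2]{BD17}.

\begin{thm}[Bourgain]\label{Bou}
For each $\de_1>0$, there are $k\ge1$ and $\eps_1>0$ with the following property.
Let $|\zeta|\ge1$, let $x_1,\ldots,x_k$ be independent random variables in $[C^{-1},C]$, and let $x_i'$ be an independent copy of $x_i$.
If $\PP(|x_i-x_i'|\le\rho)\le C\rho^{\de_1}$ for all $i$ and all $\rho\in[|\zeta|^{-1},|\zeta|^{-\eps_1}]$, then $|\E\,e(\zeta x_1\cdots x_k)|\le C'|\zeta|^{-\eps_1}$, where $C'$ depends only on $C$ and $\de_1$.
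\end{thm}

\begin{lem}[Equidistribution for independent letters]\label{equi}
For all $\eta,\kappa\in(0,1)$, there are a power of two $r$ and a multiple $l_0$ of $r$ with the following property.
Let $\ga_1,\ldots,\ga_{l_0}$ be independent, each uniformly distributed on a $q$-alphabet with at least $q^\eta$ letters.
Let $u$ and $v$ be balanced row and column vectors.
If $\Omega$ is covered by $O(q^{(1-\kappa)r})$ intervals of length $q^{-r}$, then
\[
\PP\big(\log(u\ga_1\cdots\ga_{l_0}v)\in\Omega\big)\lesssim q^{-\kappa r/2}.
\]
\end{lem}

\begin{proof}
Let $G$ be a product of $j$ such letters, and let $q^{-j}\le|I|\le q^{-1}$.
Take the largest $i$ with $|I|\le q^{-i}$.
By Lemma \ref{prod}(iii), the event $G(z)\in I$ leaves $O(1)$ choices for the first $i$ letters.
The same applies to transposes, so for every $z\in[0,\infty]$,
\begin{equation}\label{frost}
\PP(G(z)\in I)+\PP(G^T(z)\in I)\lesssim q^{-\eta i}\le|I|^{\eta/2}.
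\end{equation}

\begin{clm}
There is $j_0=j_0(\eta)$ such that if $j_0\le j\le l$ and $q^j\le|t|\le q^{j+1}$, then
\[
|\E\,e(t\log(u\ga_1\cdots\ga_lv))|\lesssim q^{-\eta/16}.
\]
\end{clm}

Take $k$ and $\eps_1$ from Theorem \ref{Bou} with $\de_1=\eta/8$.
Choose an integer $s$ with $(s-2)\eps_1\ge3$, and set $j_0=s+(2k+1)(s+2)$.
Conditioning on surplus letters and absorbing them into $v$, we may assume that the product is $\ga^-G\ga^+$, where $\ga^\pm$ are letters and $G$ has $j-s$ letters.
Write $u\ga^-$ as a multiple of $(z_-,1)$ and $\ga^+v$ as a multiple of $(z_+,1)^T$.
Since $\det G=1$,
\[
(z_-,1)\,G\,(z_+,1)^T=a^{-1}\big[(az_-+c)(az_++b)+1\big].
\]
Taking logarithms gives
\[
\log(u\ga^-G\ga^+v)=f_-(\ga^-,G)+f_+(G,\ga^+)+\frac{a^{-2}}{(z_-+c/a)(z_++b/a)}+O(a^{-4})
\]
for some functions $f_\pm$.
We have $|t|a^{-4}\lesssim q^{2s+1-j}\le q^{-1}$, so the last term can be dropped.
Two applications of Cauchy--Schwarz remove $f_\pm$, and they bound the fourth power of the remaining expectation by
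\[
\E\,e(ta^{-2}\Delta_-\Delta_+),\qquad
\Delta_-=\frac1{z_-+c/a}-\frac1{z_-'+c/a},\quad
\Delta_+=\frac1{z_++b/a}-\frac1{z_+'+b/a},
\]
where $z_\pm'$ are independent copies of $z_\pm$.
By \eqref{frost}, both $|z_\pm-z_\pm'|$ are at least $1/q$ outside an event of probability $O(q^{-\eta/2})$.
We fix such values.

Now write $G=G_0H_1G_1\cdots H_kG_k$, where $G_k$ has at least $s+2$ letters and every other factor has exactly $s+2$.
By Lemma \ref{prod}(ii),
\[
a=(1+O(q^{-s-2}))\,(u_{G_k}e_1)\prod_{i=1}^ku_{G_{i-1}}H_iv_{G_i}.
\]
Up to errors $O(q^{-s-2})$, the ratio $c/a$ is determined by $G_0$, and $b/a$ is determined by $G_k$.
Since $|t|a^{-2}\lesssim q^{s+1}$, these errors change the phase by $O(1/q)$.
So, conditionally on $G_0,\ldots,G_k$, we are left with $\E\,e(\zeta x_1\cdots x_k)$, where the variables
\[
x_i=q^{2(s+2)}(u_{G_{i-1}}H_iv_{G_i})^{-2}\simeq1
\]
are independent and $q^{s-2}\lesssim|\zeta|\lesssim q^{s+1}$.
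For large $q$, the interval $[|\zeta|^{-1},|\zeta|^{-\eps_1}]$ lies in $[q^{-s-2},q^{-2}]$.

Let $\rho$ be in the latter interval.
Let $H_i'$ be an independent copy of $H_i$, and write $u_{G_{i-1}}H_i=\alpha(1,\omega)$, $u_{G_{i-1}}H_i'=\alpha'(1,\omega')$ and $v_{G_i}=(1,z)^T$.
Then
\[
\log\frac{x_i}{x_i'}=2\log\frac{\alpha'}{\alpha}+2\log\frac{1+\omega'z}{1+\omega z},
\]
and the derivative of this expression in $z$ has size $\simeq|\omega-\omega'|$.
Thus $|x_i-x_i'|\le\rho$ implies that either $|\omega-\omega'|\le\rho^{1/2}$, or $z=1/G_i(\infty)$ lies in an interval of length $O(\rho^{1/2})$ that does not depend on $G_i$.
By \eqref{frost}, this has probability $O(\rho^{\eta/4})$ when all the letters are random.
Apply Markov's inequality and sum over dyadic $\rho$.
Outside a set of $(G_0,\ldots,G_k)$ of probability $O(q^{-\eta/4})$, the conditional probability that $|x_i-x_i'|\le\rho$ is then $O(\rho^{\eta/8})$ for all $i$ and $\rho$.
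In that case, Theorem \ref{Bou} bounds the conditional expectation by $O(q^{-3})$.
The fourth power is therefore $O(q^{-\eta/4})$, which proves the claim.

Choose a power of two $r$ with $\kappa r/2\ge j_0$, and set $N=\lceil16r/\eta\rceil$ and $l_0=3rN$.
Write the product as $S_1G_1\cdots S_NG_N$, where each $S_i$ has $r$ letters and each $G_i$ has $2r$.
By Lemma \ref{prod}(ii), the variable $Y=\log(u\ga_1\cdots\ga_{l_0}v)$ satisfies
\[
Y=\log(uS_1v_{G_1})+\sum_{i=2}^N\log(u_{G_{i-1}}S_iv_{G_i})+\log(u_{G_N}v)+O(q^{-2r}).
\]
Given the $G_i$, these terms are independent.
For $q^{\kappa r/2}\le|t|\le q^r$, the claim gives $|\E\,e(tY)|\lesssim q^{-N\eta/16}+q^{-r}\lesssim q^{-r}$.
Hence every interval $I$ of length $q^{-r}$ satisfies
\[
\PP(Y\in I)\lesssim q^{-r}\int_{|t|\le q^r}|\E\,e(tY)|\,dt\lesssim q^{-r+\kappa r/2}.
\]
Summing over the intervals that cover $\Omega$ proves the lemma.
\end{proof}

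\begin{proof}[Proof of Proposition \ref{few}]
Take $r$ and $l_0$ from Lemma \ref{equi} with $\eta=\eps/2$.
Let $N=\lceil8/\kappa\rceil$, choose $l=2^s\ge N(l_0+2r)$, and set $J=s(\lceil2l/\eps\rceil+1)$.
Let $S$ be the set of words in question, and suppose that $|S|>Q^{\eps n}$.
For a window $W$, let $S_W$ be the set of restrictions of these words to $W$, and define $\eta(W)$ by $|S_W|=Q^{\eta(W)|W|}$.
By (A3), $\eta(W)\le1$ for large $Q$.

Start from $W=(0,n]$ and divide it into $l$ equal windows $W_1,\ldots,W_l$.
If $\eta(W_j)\ge\eta(W)+\eps/(2l)$ for some $j$, replace $W$ by $W_j$ and repeat.
This can happen at most $2l/\eps$ times.
So we reach a dyadic window $W$ with $\eta(W)>\eps$ and $\eta(W_j)<\eta(W)+\eps/(2l)$ for all $j$.
Since $|S_W|\le\prod_j|S_{W_j}|$, we also have $\sum_j\eta(W_j)\ge l\eta(W)$.
With $q=Q^{|W|/l}$, it follows that
\begin{equation}\label{dense}
|S_{W_j}|\ge q^{\eps/2}\quad\text{for all }j,\qquad\qquad|S_W|\ge q^{-1}\prod_j|S_{W_j}|.
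\end{equation}
Each $S_{W_j}$ is a $q$-alphabet.
Choose one letter from each, independently and uniformly.
By \eqref{dense}, the result lies in $S_W$ with probability at least $1/q$.
We show that this is impossible.

For a word in $S$, the product of $u$ and the letters before $W$ is a vector whose entries have a known order of magnitude.
It is therefore within a factor $1+O(q^{-r})$, entry by entry, of one of $O(q^{2r})$ fixed balanced vectors $u'$.
Replacing it by $u'$ changes the numbers $\tau_i$, for $i\in W$, by $O(q^{-r})$.
Fix $u'$.

Take $N$ consecutive groups of $l_0+2r$ of the windows $W_j$, starting from $W_1$.
The last $r$ windows of a group form a dyadic window $V=(i,i+m]$ with $Q^m=q^r$.
Consider the event that $\tau_i$, computed from $u'$, lies within $O(q^{-r})$ of $\Omega_V$.
Condition on all of the random letters except the first $l_0$ of this group.
This determines $\Omega_V$, as well as the events belonging to the earlier groups.
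By Lemma \ref{equi}, the conditional probability of our event is $O(q^{-\kappa r/2})$.
All $N$ events thus occur with probability $O(q^{-4r})$.
Summing over $u'$, the random word lies in $S_W$ with probability $O(q^{-2r})$, which is a contradiction for large $Q$.
\end{proof}

\section{The upper bound}\label{UB}

We now prove Theorem \ref{main}.
By looking at level sets, it suffices to bound the matrix $(e(xy))$, with $x$ in the Cantor set and $y$ in an arbitrary set of integers.
We factor this matrix into local blocks, each of which is a matrix of the same kind with a new dilation.
For most dilations, a block satisfies a better bound than whatever bound we have assumed.
Proposition \ref{few} disposes of the entries that meet no good block.
Iterating removes every power loss.

Let $Q$ be an integer.
Write an integer $y\in[0,Q^n)$ as $y=\sum_{j=1}^ny_jQ^{j-1}$ with $0\le y_j<Q$, and put $y^{>j}=\sum_{i>j}y_iQ^{i-1}$.
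A set $E$ of such integers has {\bf branching} $\nu_1,\ldots,\nu_n\in[1,Q]$ if, among the elements of $E$ with a given value of $y^{>j}$, the digit $y_j$ takes at most $\nu_j$ values.

A {\bf configuration of depth $n$} consists of such a set $E$, of $Q$-alphabets $\cA_1,\ldots,\cA_n$ with constant $K$, and of two numbers $\la,\beta\in[K^{-1},K]$.
We call $\la$ the dilation.
Put $\cW_j=\cA_1\times\cdots\times\cA_j$ and
\[
\xi_j(w)=\frac1{\beta+\ga_1\cdots\ga_j(1)},\qquad\cN_j=Q^\de\nu_j^{1-\de},\qquad\cN=\prod_{j=1}^n\cN_j.
\]
The matrix of the configuration is
\[
M(w,y)=\cN^{-1/2}e(\la\xi_n(w)y),\qquad w\in\cW_n,\quad y\in E.
\]
Let $\row(A)$ and $\col(A)$ denote the largest $\ell^2$ norm of a row and of a column of $A$, and let $\|A\|$ denote the operator norm.
Since $\cN\ge|E|$ and $\cN\gtrsim|\cW_n|$, we have
\begin{equation}\label{triv}
\row(M)\le1,\qquad\col(M)\lesssim1,\qquad\|M\|\lesssim Q^{n/2}.
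\end{equation}
Theorem \ref{main} will follow from the next proposition.

\begin{prop}[Matrix bound]\label{mat}
For every $\eps>0$, there is $n$ such that, for every $K$, all configurations of depth $n$ satisfy $\|M\|\lesssim Q^{\eps n}$.
\end{prop}

We call two matrices {\bf equivalent} if one is obtained from the other by multiplying the $(w,y)$ entry by
\[
e\Big(f(w)+g(y)+\sum_lf_l(w)g_l(y)\Big),
\]
where all functions are real, the sum has $O(1)$ terms, and $|f_l|,|g_l|\lesssim1$.
This operation preserves $\row$ and $\col$.
Expanding the exponential of the sum in a power series shows that it changes the operator norm by a bounded factor.
For example, changing $\la$ or $\beta$ by $O(Q^{-n})$ gives an equivalent matrix.

Next we describe the factorization.
Write $w_{\le j}$ for the first $j$ letters of $w$, and let $E_j=\{y^{>j}:y\in E\}$ and $x_j=\la\xi_j$.
Define $U_j:\ell^2(\cW_{j-1}\times E_{j-1})\to\ell^2(\cW_j\times E_j)$ by
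\[
U_jf(w_{\le j},v)=\cN_j^{-1/2}\sum_{y_j}e\big(x_j(w)y_jQ^{j-1}\big)f(w_{\le j-1},v+y_jQ^{j-1}),
\]
where the sum is over the digits with $v+y_jQ^{j-1}\in E_{j-1}$.
For a window $W=(i,i+m]$, put $U_W=U_{i+m}\cdots U_{i+1}$.
This operator is block diagonal, with one block for each $(w_{\le i},v)\in\cW_i\times E_{i+m}$.
The following lemma is our version of the local comparison in \cite{CDT22}.

\begin{lem}[Comparison with a dilated model]\label{loc}
Let $(c_i,d_i)=(1,\beta)\ga_1\cdots\ga_i$.
\begin{enumerate}
\item[(i)] The operator $U_{(0,n]}$ is equivalent to the matrix $\cN^{-1/2}e(x_n(w)y)$.
\item[(ii)] The block of $U_W$ indexed by $(w_{\le i},v)$ is equivalent to the matrix of a configuration of depth $m$. Its alphabets and branching are those of the window, its set of integers depends only on $E$, $W$ and $v$, and its parameters are
\[
\la_i=\la Q^i/c_i^2\simeq1,\qquad\beta_i=d_i/c_i\simeq1.
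\]
\item[(iii)] Suppose instead that $x_j=\chi(\xi_j)$, where $|\chi'|\simeq1$ and $|\chi''|\lesssim1$. Then (i) still holds. If $i\ge m$, then (ii) holds up to complex conjugation, with $|\chi'(\xi_i)|$ in place of $\la$.
\end{enumerate}
\end{lem}

\begin{proof}
An entry of a block of $U_W$ has phase $\sum_{j\in W}x_jy_jQ^{j-1}$.
This differs from $x_{i+m}\sum_{j\in W}y_jQ^{j-1}$ by the sum of the products $[(x_{i+m}-x_j)Q^j]\cdot[y_j/Q]$, and both factors are bounded by Lemma \ref{prod}(i).
So the block is equivalent to one with phase $x_{i+m}Q^i\tilde y$, where $\tilde y=\sum_{j\in W}y_jQ^{j-1-i}<Q^m$.
Taking $W=(0,n]$ gives (i).

Let $z=\ga_{i+1}\cdots\ga_{i+m}(1)$, and let $(c',d')$ be the bottom row of $\ga_1\cdots\ga_i$.
Since $c_id'-d_ic'=1$,
\[
\xi_{i+m}=\frac{c'z+d'}{c_iz+d_i}=\frac{c'}{c_i}+\frac1{c_i^2}\cdot\frac1{\beta_i+z}.
\]
The first term only contributes a function of $\tilde y$ to the phase, which proves (ii).
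For (iii), Taylor's theorem gives $x_{i+m}=x_i+\chi'(\xi_i)(\xi_{i+m}-\xi_i)+O(Q^{-2i})$.
When $i\ge m$, the error is $O(Q^{-i-m})$, so omitting it gives an equivalent matrix.
\end{proof}

The operator norm alone does not improve under our iteration.
We therefore also keep track of how small the rows are in the part of the matrix that has large norm.
Fix a number $L\ge1$.

\begin{defn}[The classes $\cT(s)$]\label{cls}
We write $A\in\cT(s)$ if $A$ is a sum of $\lessapprox1$ matrices $B$, called pieces, each of which has a level $T\in[1,Q^{O(1)}]$ such that
\[
\|B\|\lessapprox Q^sT,\qquad\row(B)\lessapprox T^{-L},\qquad\col(B)\lessapprox1.
\]
Let $H(\si,n)$ be the statement that for every $K$, the matrices of all configurations of depth $n$ belong to $\cT(\si n)$, with uniform constants.
\end{defn}

Membership in $\cT(s)$ is preserved by equivalence and by deleting rows or columns.
If every block of $U_W$ is in $\cT(s)$, then so is $U_W$, with block diagonal pieces.
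To see this, add together the pieces whose levels lie in the same dyadic range.

Now let $B$ and $B'$ be block diagonal pieces for two adjacent windows.
Each entry of $B'B$ is a single product of an entry of $B'$ and an entry of $B$, because the row and column together determine the intermediate index.
Hence $\row$ and $\col$, like the operator norm, are submultiplicative for such products.
In other words:
\begin{equation}\label{mult}
\text{\em for adjacent windows, the exponents $s$ add and the levels $T$ multiply.}
\end{equation}
This remains true if diagonal matrices with entries of modulus at most $1$ are inserted between the factors.
In particular, $H(\si,n_0)$ implies that $U_W\in\cT(\si|W|)$ whenever $n_0$ divides $|W|$.

The next lemma is the main step.

\begin{lem}[Most dilations are good]\label{gain}
Assume $H(\si,n_0)$, where $0<\si\le1/2$.
Let $m_1$ and $m_2$ be positive multiples of $n_0$ with $m_1\le\si m_2$, and put $m=2m_2$.
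Fix all the data of a configuration of depth $m$ except for $\la$, and call its matrix $M_\la$.
Then each $w\in\cW_m$ has a set $\Omega_w\subset Q^{-m}\Z$, with
\[
|\Omega_w|\lessapprox Q^{m-\si m_1},
\]
such that for every $\la\in Q^{-m}\Z\cap[K^{-1},K]$, the rows $w$ of $M_\la$ with $\la\notin\Omega_w$ form a matrix in $\cT\big(\si m-\si m_1/(4L)\big)$.
\end{lem}

\begin{proof}
Write $\la=\la_0+kQ^{-m}$, where $\la_0\in Q^{-m_2}\Z$ and $0\le k<Q^{m_2}$.
There are $O(Q^{m_2})$ values of $\la_0$.
Fix one, and form the operators $U_j$ with dilation $\la_0$.
Since $|\xi_m-\xi_{m_2}|\lesssim Q^{-m_2}$ and $y-y^{>m_2}<Q^{m_2}$, replacing the phase $kQ^{-m}\xi_my$ by $kQ^{-m}\xi_{m_2}y^{>m_2}$ is an equivalence.
Thus $M_\la$ is equivalent to
\[
U_{(m_2,m]}\,D_k\,U_{(m_1,m_2]}\,U_{(0,m_1]},
\]
where $D_k$ is the diagonal matrix on $\cW_{m_2}\times E_{m_2}$ with entries $e(kQ^{-m}\xi_{m_2}(w')v)$.
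Decompose the three window operators into block diagonal pieces.
These pieces do not depend on $k$.
It suffices to study each of the $\lessapprox1$ products
\[
C_k=B\,D_k\,A'A,
\]
where $B$, $A'$ and $A$ are pieces of the three operators.
Let $T$ be the product of their levels.
By \eqref{mult}, $\|C_k\|\lessapprox Q^{\si m}T$, $\row(C_k)\lessapprox T^{-L}$ and $\col(C_k)\lessapprox1$.

\begin{clm}
If $\mathbf e_w$ is the basis vector of a row $w$, then
\[
Q^{-m_2}\sum_k\|C_kC_k^*\mathbf e_w\|^2\lessapprox Q^{-2\si m_1}\big(Q^{\si m}T^{1-L}\big)^2.
\]
\end{clm}

Write $w=(w',w'')$ with $w'\in\cW_{m_2}$.
The operator $F=A'A$ has blocks $F_v$ indexed by $v\in E_{m_2}$, and $B$ has blocks $B_{\tilde w}$ indexed by $\tilde w\in\cW_{m_2}$.
Put
\[
g_{\tilde w}(v)=\overline{B_{w'}(w'',v)}\;(F_vF_v^*)(\tilde w,w'),\qquad\Delta_{\tilde w}=\xi_{m_2}(\tilde w)-\xi_{m_2}(w').
\]
Multiplying out gives
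\begin{equation}\label{expand}
\|C_kC_k^*\mathbf e_w\|^2=\sum_{\tilde w}\Big\|\sum_ve(kQ^{-m}\Delta_{\tilde w}v)\,g_{\tilde w}(v)\,B_{\tilde w}(\cdot,v)\Big\|^2.
\end{equation}
If $\Pi$ is the projection onto a set of words $\tilde w$, then $\|\Pi F_vF_v^*\mathbf e_{w'}\|\le\|\Pi F\|\row(F)$.
Summing over that set therefore gives
\begin{equation}\label{gsum}
\sum_{\tilde w}\|g_{\tilde w}\|^2\le\|\Pi F\|^2\row(F)^2\row(B)^2\lessapprox\|\Pi F\|^2\,T^{-2L}.
\end{equation}

First consider the far words, those with $|\Delta_{\tilde w}|\ge Q^{-m_1}$.
The numbers $v/Q^{m_2}$ are distinct integers in $[0,Q^{m_2})$.
So the inner sum in \eqref{expand} is a vector-valued trigonometric polynomial of degree less than $Q^{m_2}$, evaluated at the points $kQ^{-m_2}\Delta_{\tilde w}$.
These points lie in a bounded interval and are $Q^{-m_2-m_1}$-separated.
The large sieve inequality states that $\sum_k\|P(t_k)\|^2\le(D+\rho^{-1})\int_0^1\|P\|^2$ when $P$ has $D$ consecutive frequencies and the $t_k$ are $\rho$-separated modulo $1$.
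Applying it to $O(1)$ groups of our points shows that the average over $k$ of a far term is $O(Q^{m_1}\col(B)^2\|g_{\tilde w}\|^2)$.
By \eqref{gsum}, the far words contribute
\[
\lessapprox Q^{m_1}\|F\|^2T^{-2L}\lessapprox Q^{m_1-2\si m_2}\big(Q^{\si m}T^{1-L}\big)^2.
\]
This is acceptable because $m_1-2\si m_2\le-m_1\le-2\si m_1$.

By Lemma \ref{prod}(iii), the remaining words have only $O(1)$ different prefixes of length $m_1$.
Let $\Pi$ be the projection onto one prefix.
It commutes with $A'$, and each block of $\Pi A$ has a single nonzero row.
Hence $\|\Pi F\|\le\|A'\|\row(A)\lessapprox\|A'\|$.
By \eqref{gsum}, these words contribute
\[
\lessapprox\|B\|^2\|A'\|^2T^{-2L}\lessapprox Q^{2\si(m-m_1)}T^{2-2L}
\]
for every $k$.
This proves the claim.

Let $\Omega_w$ consist of those $\la$ for which some product $C_k$ violates
\begin{equation}\label{good}
\|C_kC_k^*\mathbf e_w\|\le Q^{-\si m_1/2}\,Q^{\si m}T^{1-L}.
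\end{equation}
The claim and Chebyshev's inequality give the stated bound on $|\Omega_w|$.

Fix $\la$, and use the singular value decomposition to write $C_k=C^-+C^+$, where $C^+$ carries the singular values larger than $s_0=Q^{-\si m_1/4}Q^{\si m}T$.
Each of $C^\pm$ is obtained by multiplying $C_k$ by an orthogonal projection, on either side.
So neither $\row$ nor $\col$ increases.
Since $\|C^-\|\le s_0$, the matrix $C^-$ is a piece of level $T$ for $\cT(\si m-\si m_1/4)$.
If $\la\notin\Omega_w$, then \eqref{good} gives
\[
\|(C^+)^*\mathbf e_w\|\le s_0^{-1}\|C_kC_k^*\mathbf e_w\|\le Q^{-\si m_1/4}T^{-L}=(T')^{-L},\qquad T'=Q^{\si m_1/(4L)}T.
\]
Moreover, $\|C^+\|\lessapprox Q^{\si m}T=Q^{\si m-\si m_1/(4L)}T'$.
Thus these rows of $C^+$ form a piece of level $T'$ for the required class.
\end{proof}

We now combine Lemma \ref{gain} with Proposition \ref{few}.

\begin{proof}[Proof of Proposition \ref{mat}]
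Fix $\si_0\in(0,1/2)$.
We show that there is $c_0>0$, depending only on $\si_0$ and $L$, such that if $H(\si,n_0)$ holds with $\si\in[\si_0,1/2]$, then $H(\si-c_0,n)$ holds for some $n$.

Let $P=\lceil1/\si_0\rceil$ and $\kappa=\si_0/(4P)$, and take $J=J(\si_0,\kappa)$ from Proposition \ref{few}.
Put $n_1=2Pn_0$ and $n=2^Jn_1$, and consider a configuration of depth $n$.
Group its letters into words of length $n_1$, which form $Q^{n_1}$-alphabets.
We use the windows $W=(i,i+m]$ that are dyadic for this grouping.
Lemma \ref{gain} applies to each of them with $m_2=m/2$ and $m_1=m/(2P)$, and we have $\si m_1\ge2\kappa m$.

An entry $(w,y)$ selects the block of $U_W$ indexed by $(w_{\le i},y^{>i+m})$, and a row of that block.
Round the parameters $\la_i$ and $\beta_i$ of Lemma \ref{loc} down to $Q^{-m}\Z$, which is an equivalence.
Call $W$ {\bf resonant} for $(w,y)$ if the rounded $\la_i$ lies in the set that Lemma \ref{gain} attaches to this row.
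Here those sets are chosen once and for all for each $W$, each value of $y^{>i+m}$ and each rounded $\beta_i$.
Resonance of $W$ depends only on $(w_{\le i+m},y^{>i+m})$.
Selecting the entries for which $W$ is resonant, or those for which it is not, thus amounts to inserting a diagonal projection after $U_{i+m}$.

Order the windows by decreasing length, breaking ties arbitrarily, and write
\[
U_{(0,n]}=V_*+\sum_WV_W.
\]
Here $V_W$ keeps the entries for which $W$ is the first window that is not resonant, and $V_*$ keeps the entries for which all windows are resonant.

Consider $V_W$, where $|W|=m$.
The right endpoint of every earlier window is a multiple of $m$.
So $V_W$ is the product of the operators belonging to the dyadic windows of length $m$, with diagonal projections between them.
Each factor is in $\cT(\si m)$.
By Lemma \ref{gain}, the factor belonging to $W$, restricted to its non-resonant rows, is in $\cT(\si m-\kappa m/(2L))$.
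Since $m\ge2^{-J}n$, \eqref{mult} gives
\[
V_W\in\cT\big((\si-2^{-J}\kappa/(2L))n\big).
\]

Next consider a column $y$ of $V_*$.
We have $\log c_i=\tau_i(w)$ with $u=(1,\beta)$, and $\la_i=\la Q^ie^{-2\tau_i}\simeq1$.
If $i>0$, then $i\ge m$.
Applying Lemma \ref{prod}(i) to the transpose then shows that the letters in $(i-m,i]$ determine $\beta_i$ up to $O(Q^{-m})$, so they leave $O(1)$ choices for its rounded value.
If $i=0$, then $\beta_i=\beta$.
Hence resonance of $W$ confines $\tau_i$ to $\lessapprox Q^{(1-2\kappa)m}$ intervals of length $Q^{-m}$, which depend only on $y$ and on the letters in $(i-m,i+m]$.
By Proposition \ref{few}, for large $Q$ the column has at most $Q^{\si_0n}$ nonzero entries.
The Hilbert--Schmidt norm then gives
\[
\|V_*\|^2\le Q^{\si_0n}|E|/\cN\le Q^{\si_0n}.
\]
Together with \eqref{triv}, this shows that $V_*\in\cT(\si_0n/2)$, with level $1$.

There are $O(1)$ windows, and $M$ is equivalent to $U_{(0,n]}$.
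So $H(\si-c_0,n)$ holds with $c_0=\min\{\si_0/2,\,2^{-J}\kappa/(2L)\}$.

By \eqref{triv}, $H(1/2,1)$ holds.
After finitely many steps, we obtain $H(\si_0,n)$ for some $n$.
The matrix $M$ has $O(Q^n)$ rows, so a piece $B$ of level $T$ satisfies
\[
\|B\|\lessapprox\min\{Q^{\si_0n}T,\;Q^{n/2}T^{-L}\}\le Q^{(\si_0+1/(2L))n}.
\]
Taking $L=1+1/\eps$ and $\si_0<\min\{\eps/2,1/2\}$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $R$ is large.
Fix $\eps>0$, and let $n_0$ be the depth given by Proposition \ref{mat}.
Put $n=n_0\lceil1/\eps\rceil$ and $Q=\lceil R^{1/n}\rceil$, so that $Q^n\simeq R$.
Let $\Xi$ be as in Definition \ref{LpDef}, and let $f(y)=\sum_{x\in\Xi}a_xe(xy)$ with $\sum|a_x|^2=1$.
We first show that every set $E$ of integers in $[0,R)$ satisfies
\begin{equation}\label{level}
\sum_{y\in E}|f(y)|^2\lessapprox R^{\de+3\eps}|E|^{1-\de}.
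\end{equation}

Split $E$ according to the dyadic size of the number of digits $y_1$ that occur with the given $y^{>1}$.
Split each resulting class according to the number of digits $y_2$ that occur with the given $y^{>2}$, and continue in this way.
Later splittings do not disturb the earlier counts.
We obtain $\lessapprox1$ sets, each of which has branching with $\prod\nu_j\lesssim|E|$.
So we may assume that $E$ is one of these sets, and then $\cN\lesssim R^\de|E|^{1-\de}$.

By Lemma \ref{cover}, $\Xi$ splits into $O(1)$ parts, each of which injects into some $\cW_n$ in such a way that $x=\chi(\xi_n(w))+O(Q^{-n})$.
Here $\beta=1$ and $\chi(\xi)=\phi(\psi(1/\xi-1))$.
On each part, Lemma \ref{loc}(iii) shows that $\cN^{-1/2}(e(xy))$ is equivalent to a submatrix of $U_{(0,n]}$.
Factor this operator into windows of length $n_0$.
The first factor has norm $O(Q^{n_0/2})$, by the Hilbert--Schmidt bound on its blocks.
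Every other factor has norm $O(Q^{\eps n_0})$, by Lemma \ref{loc}(iii) and Proposition \ref{mat}.
The product has norm $O(Q^{3\eps n/2})$, and \eqref{level} follows.

Let $p_0=2/\de$.
Applying \eqref{level} to the set $E_s$ of integers in $[0,R)$ where $|f|>s$ gives $s^{p_0}|E_s|\lessapprox R^{1+3\eps/\de}$.
Since $|f|\lesssim R^{\de/2}$, summing over dyadic $s\ge1$ yields
\[
\sum_{y\in\Z\cap[0,R)}|f(y)|^{p_0}\lessapprox R^{1+3\eps/\de}.
\]
The same holds for $f(\cdot+t)$, whose coefficients have the same moduli.
Integrating over $t\in[0,1]$ and recalling that $\eps$ is arbitrary, we get the upper bound for $p=p_0$.
It follows for $p<p_0$ from H\"older's inequality, and for $p>p_0$ from $|f|\lesssim R^{\de/2}$.

For the lower bound, a single frequency gives $\Lambda_p\ge1$.
Now take $\Xi\subset\phi(X)$ with $|\Xi|\simeq R^\de$ and $a_x=1$.
Then $|f(y)|\gtrsim|\Xi|$ on an interval $[0,c]$, so $\Lambda_p\gtrsim R^{\de/2-1/p}$.
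\end{proof}

\section{The restriction and energy bounds}\label{Cons}

Both remaining theorems follow from a local form of \eqref{ext}.
We continue to write $p_0=2/\de$, and we normalize the Fourier transform by $\widehat\mu(y)=\int e(xy)\,d\mu(x)$.

\begin{prop}[Local restriction]\label{locRes}
Let $\mu$ be as in Theorem \ref{energy}.
For every $\eps>0$ and every interval $I$ of length $R\ge1$,
\[
\|\widehat{f\,d\mu}\|_{L^{p_0}(I)}\lesssim R^\eps\|f\|_{L^2(\mu)}.
\]
\end{prop}

\begin{proof}
After modulating $f$, we may take $I=[0,R]$.
Let $\Xi$ be the set of $x\in R^{-1}\Z$ for which $I_x=[x,x+1/R)$ meets $\phi(X)$.
Expanding the exponential on each $I_x$ gives
\[
\widehat{f\,d\mu}(y)=\sum_{l\ge0}\frac{(2\pi iy/R)^l}{l!}\sum_{x\in\Xi}a_{x,l}\,e(xy),\qquad a_{x,l}=\int_{I_x}(R(t-x))^lf(t)\,d\mu(t).
\]
By Cauchy--Schwarz, $\sum_x|a_{x,l}|^2\lesssim R^{-\de}\|f\|_{L^2(\mu)}^2$.
By Theorem \ref{main}, the inner sum has $L^{p_0}(I)$ norm $O(R^{1/p_0+\eps-\de/2}\|f\|_{L^2(\mu)})$.
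Since $1/p_0=\de/2$, summing over $l$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
The sum $x_1+\cdots+x_k$ lies in one of $O(h^{-\min(k\de,1)})$ intervals of length $h$, so the lower bound follows from Cauchy--Schwarz.
For the upper bound, majorizing the indicator of $[-h,h]$ by a Fej\'er kernel gives
\[
\mathcal E_k(\mu,h)\lesssim h\int_{|y|\le1/h}|\widehat\mu(y)|^{2k}\,dy.
\]
By Proposition \ref{locRes}, the average of $|\widehat\mu|^{p_0}$ over this interval is $O(h^{1-\eps})$.
If $2k\ge p_0$, we use $|\widehat\mu|\le1$ to get the bound $h^{1-\eps}$.
If $2k<p_0$, H\"older's inequality gives the bound $h^{(1-\eps)k\de}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{restr}]
We follow the argument of Tomas \cite{To75}.
By \cite[Theorem 2]{BD17}, there is $\eps_0>0$ such that $|\widehat\mu(y)|\lesssim|y|^{-\eps_0}$.
By duality, \eqref{ext} is equivalent to the boundedness of convolution with $\widehat\mu$ from $L^{p'}$ to $L^p$.
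Use a smooth dyadic partition of unity to write $\widehat\mu=\sum_{j\ge0}K_j$, where $K_j$ is supported in $|y|\simeq2^j$ for $j\ge1$ and $K_0$ is supported in $|y|\lesssim1$.
Convolution with $K_j$ has norm $O(2^{-j\eps_0})$ from $L^1$ to $L^\infty$.

By Proposition \ref{locRes} and its dual, convolution with $\widehat\mu$ has norm $O(2^{j\eps})$ from $L^{p_0'}(I)$ to $L^{p_0}(I')$, for any intervals $I$ and $I'$ of length $O(2^j)$.
Fourier expansion of the cutoff writes $K_j$ as an integral of modulations of $\widehat\mu$ against a function with bounded $L^1$ norm.
So the same local bound holds for $K_j$.
Since $K_j$ is supported in $|y|\lesssim2^j$ and $p_0\ge p_0'$, summing over intervals gives the bound $O(2^{j\eps})$ from $L^{p_0'}(\R)$ to $L^{p_0}(\R)$.
For $p>p_0$ and small enough $\eps$, interpolation gives a bound from $L^{p'}$ to $L^p$ that decays geometrically in $j$.
This proves \eqref{ext}.

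Finally, the case $k=1$ of the lower bound in Theorem \ref{energy} gives $\int_{-R}^R|\widehat\mu|^2\gtrsim R^{1-\de}$.
If $\widehat\mu\in L^p$ with $p\ge2$, then H\"older's inequality bounds this integral by $O(R^{1-2/p})$, which forces $p\ge2/\de$.
If $\widehat\mu\in L^p$ with $p<2$, then $\widehat\mu\in L^2$ because it is bounded, and this has just been excluded.
Thus \eqref{ext} fails for $p<2/\de$, already when $f=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW26} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{BS11} J.-G. Bak and A. Seeger, \emph{Extensions of the Stein--Tomas theorem}, Math. Res. Lett. 18 (2011).

\bibitem{Bo89} J. Bourgain, \emph{Bounded orthogonal systems and the $\Lambda(p)$-set problem}, Acta Math. 162 (1989).

\bibitem{Bo10} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

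\bibitem{BD17} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).

\bibitem{BG11} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{CDGJLM} A. Chang, J. de Dios Pont, R. Greenfeld, A. Jamneshan, Z. K. Li and J. Madrid, \emph{Decoupling for fractal subsets of the parabola}, Math. Z. 301 (2022).

\bibitem{CS17} X. Chen and A. Seeger, \emph{Convolution powers of Salem measures with applications}, Canad. J. Math. 69 (2017).

\bibitem{CDT22} L. Cladek, B. Davey and K. Taylor, \emph{Upper and lower bounds on the rate of decay of the Favard curve length for the four-corner Cantor set}, Indiana Univ. Math. J. 71 (2022).

\bibitem{CT21} L. Cladek and T. Tao, \emph{Additive energy of regular measures in one and higher dimensions, and the fractal uncertainty principle}, Ars Inven. Anal. (2021).

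\bibitem{CT65} J. W. Cooley and J. W. Tukey, \emph{An algorithm for the machine calculation of complex Fourier series}, Math. Comp. 19 (1965).

\bibitem{Dy19} S. Dyatlov, \emph{An introduction to fractal uncertainty principle}, J. Math. Phys. 60 (2019).

\bibitem{DJ17} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. 354 (2017).

\bibitem{DZ16} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).

\bibitem{HL13} K. Hambrook and I. \L aba, \emph{On the sharpness of Mockenhaupt's restriction theorem}, Geom. Funct. Anal. 23 (2013).

\bibitem{HS12} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{Ka24} A. Kangabire, \emph{Bounds on the fractal uncertainty exponent and a spectral gap}, arXiv:2406.06815.

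\bibitem{LMT26} I. \L aba, A. McDonald and K. Taylor, \emph{Favard length and generalized projections}, arXiv:2607.28793.

\bibitem{LW18} I. \L aba and H. Wang, \emph{Decoupling and near-optimal restriction estimates for Cantor sets}, Int. Math. Res. Not. (2018).

\bibitem{LS26} F. Lequen and T. Sahlsten, \emph{Quantitative Fourier decay for Patterson--Sullivan measures of dimension larger than $1/2$}, arXiv:2607.18010.

\bibitem{Mi02} T. Mitsis, \emph{A Stein--Tomas restriction theorem for general measures}, Publ. Math. Debrecen 60 (2002).

\bibitem{Mo00} G. Mockenhaupt, \emph{Salem sets and restriction properties of Fourier transforms}, Geom. Funct. Anal. 10 (2000).

\bibitem{MY01} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

\bibitem{Ru60} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. 9 (1960).

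\bibitem{Sh19} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

\bibitem{To75} P. A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. 81 (1975).

\end{thebibliography}

\end{document}
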